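\documentclass{amsart}
\usepackage{amssymb}
\title{Kronecker--Weber for nilpotent-by-abelian extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Af}{{\mathbb A}_f}
\newcommand{\QQbar}{\overline{\QQ}}
\newcommand{\Qab}{\QQ^{\rm ab}}
\newcommand{\Qcirc}{\QQ_\ell^{\rm circ}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\ebold}{{\mathbf e}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
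\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Cl}{Cl}
\newtheorem*{Main}{Main Theorem}
\newtheorem*{Extension}{Extension Theorem}
\newtheorem*{Vanishing}{Vanishing Theorem}
\newtheorem*{Corollary}{Corollary}
\newtheorem{Proposition}[subsection]{Proposition}
\newtheorem{Lemma}[subsection]{Lemma}

\begin{document}
\begin{abstract}
Fix a prime $\ell$. Call an algebraic number \emph{$\ell$-circular} if it can be reached from $0$, $\infty$ and the roots of unity by the Anderson--Ihara process of forming cross ratios and extracting $\ell$-th roots. We prove that the $\ell$-circular numbers generate the maximal pro-$\ell$ extension of $\Qab$. Hence a finite Galois extension of $\QQ$ lies in a field generated by circular numbers if and only if the commutator subgroup of its Galois group is nilpotent. This covers all nilpotent and all metabelian extensions of $\QQ$. The proof combines a vanishing theorem for the homology of $\GL_n(\QQ)$ with a cup product argument in cyclotomic towers.
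\end{abstract}
\maketitle

\section{Introduction}

Fix a prime $\ell$. Consider the smallest family of finite subsets of $\PP^1(\QQbar)$ that contains all the sets
$$S_N:=\{0,\infty\}\cup\mu_N\qquad(N\geq 1)$$
and is stable under the following two operations:
\begin{itemize}
\item Apply to $S$ a fractional linear transformation that carries three points of $S$ to $0,1,\infty$.
\item Replace $S$ by $S^{1/\ell}:=\{z\mid z^\ell\in S\}$.
\end{itemize}
We call the finite points of the sets in this family \emph{$\ell$-circular numbers}. They are instances of the higher circular units of Anderson and Ihara \cite{AI}. For example, if $\zeta$ is a root of unity, then
$$\zeta,\qquad \sqrt{1-\zeta},\qquad\sqrt{1-\sqrt{1-\zeta}}$$
are $2$-circular. Let $\Qcirc$ be the field generated by the $\ell$-circular numbers. By construction it is contained in the maximal pro-$\ell$ extension $\Qab(\ell)$ of $\Qab$. Our purpose is to show that the two fields are equal.

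Let $\Pi_N$ be the geometric pro-$\ell$ fundamental group of $\PP^1-S_N$, based at the standard tangent vector at $0$. We prove the following.

\begin{Main}
For every prime $\ell$ one has
$$\Qcirc=\Qab(\ell).$$
This field is also the fixed field of the kernel of the action of $\Gal(\QQbar/\QQ)$ on $\prod_N\Pi_N$.
\end{Main}

For $K/\QQ$ Galois, $\Gal(K\Qab/\Qab)$ is the commutator subgroup of $\Gal(K/\QQ)$. Letting $\ell$ vary, we get the following.

\begin{Corollary}
A finite Galois extension $K/\QQ$ is contained in the compositum of the fields $\Qcirc$ if and only if the commutator subgroup of $\Gal(K/\QQ)$ is nilpotent.
\end{Corollary}

The Kronecker--Weber theorem says that the starting sets $S_N$ already account for the abelian extensions of $\QQ$. Anderson \cite{Anderson} showed that square roots of cyclotomic numbers account for the next small step, the maximal central extension $\QQ^{{\rm ab}+\epsilon}$ of exponent $2$ of $\Qab$. The Corollary says that by continuing the process one reaches the nilpotent extensions of every class, the supersolvable extensions and the metabelian extensions, with no restriction on ramification.

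We do not obtain everything that Anderson obtained for his step. Our generators are redundant, whereas his form a basis. We also give no bound on the level $N$ needed for a given field.

The closest earlier work concerns a fixed level. Ihara asked whether $\Pi_1$ cuts out the maximal pro-$\ell$ extension of $\QQ(\mu_\ell)$ unramified outside $\ell$. For odd regular $\ell$ this follows from the work of Sharifi \cite{Sharifi} and Brown \cite{Brown}, and Ishii \cite{Ishii} has a conditional elliptic analogue. We do not address that question. Goncharov \cite{Goncharov} found that at large prime level the Galois Lie algebra acting on $\Pi_N$ has relations coming from modular forms. We use all levels at once, and the distribution relations between levels are what make the proof work.

There are two main steps. The first is the ``Extension Theorem'' (\S\ref{ss:Omega}). It says that the Galois representations built from the groups $\Pi_N$ are closed under extensions of sufficiently high weight. We deduce it from the ``Vanishing Theorem'' (\S\ref{ss:R}), which concerns the homology of $\GL_n(\QQ)$ with coefficients in a mixture of the Steinberg module and the universal distribution. The second step (\S\ref{s:Main}) shows that a field with this closure property has no cyclic extension of degree $\ell$. It uses the Ferrero--Washington theorem and, for $\ell=2$, Anderson's theorem.

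Several ideas are borrowed. The link between cyclotomic polylogarithms and the cohomology of $\GL_n$ is Goncharov's \cite{Goncharov}. Its formulation through the bar complex of Steinberg modules is due to Charlton, Radchenko and Rudenko \cite{CRR}, building on \cite{MNP}. Modulo weight one, a surjectivity statement like the one in \S\ref{ss:ProofExt} is proved in \cite{CGRR}; for us weight one is essential. Kupers, Rudenko and Sierra \cite{KRS} use the homology of $\GL_n$ to show that polylogarithms with arbitrary arguments in a number field give all its mixed Tate motives. Our use of Hecke operators was suggested by \cite{BY} and by the Eisenstein property of cyclotomic symbols \cite{Busuioc}. The second step was suggested by the cup products of McCallum and Sharifi \cite{MS} and by Kurihara's capitulation theorem \cite{Kurihara}.

\section{Galois-theoretic background}

\subsection{Notation}
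Write $G_K$ for the absolute Galois group of $K$, and $G_{K,S}$ for its maximal quotient unramified outside $S$ and $\infty$. Put $\ebold(a):=e^{2\pi i a}$, and identify $\QQ/\ZZ$ with $\Af/\hat\ZZ$, where $\Af$ is the ring of finite adeles.

The following result is due to Anderson and Ihara \cite{AI}. We include a proof for the reader's convenience.

\begin{Proposition}\label{p:AI}
The group $\Gal(\QQbar/\Qcirc)$ acts trivially on $\Pi_N$.
\end{Proposition}
\proof
Realize $\Pi_N$ as the Galois group of a field of Puiseux series in $t$ over $\QQbar(t)$. The group $G_\QQ$ acts on $\Pi_N$ through its action on coefficients. Apply a sequence of the two operations simultaneously to the function $t$ and to the set $S_N$, making any choices of $\ell$-th roots. Call the resulting function $h$ \emph{elementary}, and let $S$ be the resulting set. Then $t=\phi(h)$ for a rational function $\phi$, and $S=\phi^{-1}(S_N)$. The stabilizer $\Pi_h$ of $h$ is free pro-$\ell$ on inertia generators at the finite points of $S$.

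We claim that $\Pi_N$ permutes the elementary functions faithfully. Suppose that $\alpha\neq1$ fixes them all. Choose $h$ and $c$ with $\alpha\in\gamma_c(\Pi_h)\setminus\gamma_{c+1}(\Pi_h)$ and $c$ minimal, where $\gamma_\bullet$ is the lower central series. After a change of coordinate we may assume that the variable attached to $0\in S$ occurs in the degree $c$ term of the Magnus expansion of $\alpha$. By minimality $\alpha\in\gamma_c(\Pi_{h^{1/\ell^j}})$ for all $j$. Hence $\alpha\in\gamma_c(\Pi')$, where $\Pi':=\bigcap_j\Pi_{h^{1/\ell^j}}$. But $\Pi'$ is normally generated by the other generators. So every nonconstant monomial in the expansion of $\alpha$ contains at least $c$ other variables, a contradiction.

It remains to show that every elementary $h$ has its coefficients in $\Qcirc$. By induction it suffices to see that the leading coefficient of $h$ has its $\ell$-th roots in $\Qcirc$. The zeros and poles of $\phi$ lie in $S$, and $\phi$ takes the value $1$ on $S$. So some $\ell$-power of the leading coefficient lies in the group generated by the differences of finite points of $S$. Such a difference $s-s'=s(1-s'/s)$ is, up to sign, a product of $\ell$-circular numbers. All $\ell$-power roots of these are $\ell$-circular.
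\qed

\subsection{Tate representations}\label{ss:Tate}
A \emph{Tate representation} is a finite-dimensional $\QQ_\ell$-representation $M$ of $G_{F,S}$, for some cyclotomic field $F$ and finite set $S$, with a stable decreasing filtration whose $i$-th graded piece is a sum of copies of $\QQ_\ell(i)$. We call the integers $i$ that occur the \emph{weights} of $M$. We allow $F$ and $S$ to be enlarged at will.

These representations form a Tannakian category with group $\cU\rtimes\mathbb G_m$, where $\cU$ is prounipotent (cf.\ \cite{HM}). We fix a tensor splitting of the filtrations. The group $G_{\Qab}$ then acts through a homomorphism to $\cU(\QQ_\ell)$. The space of primitive elements of the graded Hopf algebra $\cO(\cU)$ is
$$V=\bigoplus_{k\geq1}V_k,\qquad V_k:=\varinjlim_{F,S}H^1(G_{F,S},\QQ_\ell(k)).$$
Put $V^+:=\bigoplus_{k\geq2}V_k$.

Choose a graded projection $\cO(\cU)\to V$ that kills $1$ and all products of elements of positive degree. It induces an embedding of Hopf algebras
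$$\cO(\cU)\hookrightarrow T(V)=\bigoplus_m V^{\otimes m},$$
where $T(V)$ has the shuffle product and the deconcatenation coproduct. We call $m$ the \emph{length}, and we write concatenation as juxtaposition. The matrix of coefficients of a Tate representation then has the form
\begin{equation}\label{e:C}
C=1+D+DD+DDD+\cdots,
\end{equation}
where $D$ has entries in $V$. Applying $y\in V^*$ to $D$ gives the action $D_y$ of an element of the Lie algebra of $\cU$.

\subsection{The action on $\Pi_N$}\label{ss:action}
We recall some known facts; see \cite[\S\S5--6]{DG} and \cite{HM}. The completion of $\ZZ_\ell[[\Pi_N]]\otimes\QQ_\ell$ at its augmentation ideal is a limit of Tate representations of $G_{\QQ(\mu_N)}$ unramified outside $N\ell$. It is the ring of noncommutative power series in variables $X$ and $X_a$ $(a\in\frac1N\ZZ/\ZZ)$, attached to the punctures $0$ and $\ebold(a)$. The action of $\cU$ is given by
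$$X\mapsto X,\qquad X_b\mapsto\Phi_bX_b\Phi_b^{-1}.$$
Here $\Phi_b$ has coefficients in $\cO(\cU)$ and is a group-like series in the free variables $X_a^{(j)}:=\ad(X)^jX_a$.

For $a\neq b$ the coefficient of $X_a^{(k-1)}$ in $\Phi_b$ is an element $[a-b]_k$ of $V_k$ that depends only on $k$ and $a-b$. It is, up to sign, the cyclotomic element of Deligne and Soul\'e. These elements have the following properties.
\begin{enumerate}
\item[(D1)] $[a]_k=n^{k-1}\sum_{na'=a}[a']_k$ for $0\neq a\in\QQ/\ZZ$ and $0\neq n\in\ZZ$.
\item[(D2)] $\pm[a]_1$ is the Kummer class of $1-\ebold(a)$.
\item[(D3)] For $k\geq2$ the elements $[a]_k$ span $V_k$.
\end{enumerate}
Property (D3) combines two theorems. The motivic cyclotomic elements span $K_{2k-1}(F)\otimes\QQ$ (Beilinson; see \cite{DG,HW}), and $K_{2k-1}(F)\otimes\QQ_\ell\cong H^1(G_{F,S},\QQ_\ell(k))$ \cite{Soule,DF}.

\subsection{The field $\Omega$}\label{ss:Omega}
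Let $J_a$ be the closed ideal generated by $X_a$. The group $G_\QQ$ permutes these ideals. Let $\mathbf A_{N,r}$ be the quotient of the power series ring by $\sum_aJ_a^2$ and by the $r$-th power of the augmentation ideal. Let $\Omega$ be the compositum of $\Qab$ and the fields cut out by all the $\mathbf A_{N,r}$. It is Galois over $\QQ$, and Proposition~\ref{p:AI} gives
\begin{equation}\label{e:sandwich}
\Omega\subseteq\Qcirc\subseteq\Qab(\ell).
\end{equation}

Let $\cA\subseteq\cO(\cU)$ be the Hopf subalgebra generated by the matrix coefficients of the $\mathbf A_{N,r}$. As an algebra it is generated by the coefficients
\begin{equation}\label{e:gen}
\text{of }\ X_{a_1}^{(j_1)}\cdots X_{a_m}^{(j_m)}X_b\ \text{ in }\ \Phi_bX_b\Phi_b^{-1}\qquad(a_1,\dots,a_m,b\text{ distinct}).
\end{equation}
Call a Tate representation \emph{circular} if its matrix coefficients lie in $\cA$. Circular representations are stable under the tensor operations and Tate twists, and $G_\Omega$ acts trivially on them. By (D2), the field $\Omega$ contains all $\ell$-power roots of the numbers $1-\ebold(a)$, and hence of all rational numbers.

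\begin{Extension}
If $M$ is a circular representation of $G_{F,S}$ with all weights at least $2$, then every class in $H^1(G_{F,S},M)$ restricts to zero on $G_\Omega$.
\end{Extension}

\section{Steinberg modules and the Extension Theorem}

\subsection{Good vectors}
Let $W$ be a $\QQ$-vector space of dimension $n$. The Steinberg module $\St(W)$ is the $\QQ$-span of the differential forms
$$\langle v_1,\dots,v_n\rangle:=d\log v_1\wedge\dots\wedge d\log v_n\qquad(0\neq v_i\in W).$$
These symbols are alternating, depend only on the lines $\QQ v_i$, vanish for dependent vectors, and satisfy $\sum_i(-1)^i\langle v_0,\dots,\hat v_i,\dots,v_n\rangle=0$. This is a complete set of relations. We put $\St(0):=\QQ$.

Put $W^\vee:=\Hom_\QQ(W,\Af)$. Given $x\in W^\vee$, call a vector $v$, or the line it spans, \emph{good} if $x(v)\neq0$, and \emph{bad} otherwise. Let $\St_x(W)$ be the span of the symbols whose entries are all good.

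Wedge product defines a bar complex with terms
$$B_s(W)_x:=\bigoplus_{W=W_1\oplus\dots\oplus W_s,\ W_i\neq0}\St_x(W_1)\otimes\dots\otimes\St_x(W_s).$$
The top term $B_n(W)_x$ has as a basis the words $[v_1|\dots|v_n]$ of independent good lines. Let $K(W)_x$ be the kernel of the differential on it. It consists of the combinations of words that are killed by wedging any two adjacent positions. These kernels are stable under shuffle product.

For a basis $u_1,\dots,u_n$ of $W$ define, recursively from $I(\emptyset):=1$,
$$I(u_1,\dots,u_n):=\sum_{i=1}^n\big([u_i-u_{i+1}]-[u_i-u_{i-1}]\big)\,\big|\,I(u_1,\dots,\hat u_i,\dots,u_n).$$
Here $u_{n+1}:=0$, and the term involving $u_0$ is omitted. Call $I(u)$ \emph{good} if all the $u_i$ and all the $u_i-u_j$ $(i\neq j)$ are good. In that case $I(u)\in K(W)_x$. Indeed, deleting $u_i$ and $u_j$ in the two possible orders gives two wedge products with sum zero. This is clear if $i,j$ are not adjacent, and otherwise it follows from the three-term relation.

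\begin{Lemma}\label{l:Koszul}
The complex $B_\bullet(W)_x$ is exact except in degree $n$. The space $K(W)_x$ is spanned by shuffle products of good elements $I(u)$.
\end{Lemma}
\proof
We may assume $x\neq0$. Take a finite spanning set of good lines. Choose a linear form $h$ on $W$ that vanishes on none of them, and represent them by vectors $u$ with $h(u)=1$. For generic $h$ all the differences $u-u'$ are good. Adjoin these differences, which lie in $\ker h$, and repeat the process inside $\ker h$. We obtain a supersolvable arrangement of good lines. Thus $B_\bullet(W)_x$ is a filtered union of the analogous complexes for supersolvable arrangements.

The Orlik--Solomon algebra of such an arrangement is Koszul, and its Koszul dual is the enveloping algebra of the holonomy Lie algebra $\mathfrak h$ \cite{SY}. The bar complex of the Orlik--Solomon algebra is graded by degree and by the span of the lines involved. Our complex is the summand of degree $n$ and span $W$. This proves the first assertion.

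The Lie algebra $\mathfrak h$ has a generator $\xi_L$ for each line of the arrangement, and a relation $[\xi_L,\sum_{L'\subset Q}\xi_{L'}]=0$ for each plane $Q\supset L$. By these relations, the generators attached to lines outside $\ker h$ generate a subalgebra that is an ideal. This ideal contains every element of span $W$.

Now a linear form on $K(W)_x$ (for the finite arrangement) that kills all shuffle products is an element of $\mathfrak h$ of degree $n$ and span $W$. It is therefore a polynomial in the generators outside $\ker h$. The only word of $I(u_1,\dots,u_n)$ with no letter in $\ker h$ is $[u_n|\dots|u_1]$. So if the linear form also kills these elements $I(u)$, it is zero. The second assertion follows by induction on $n$.
\qed

\medskip
For a subspace $U\subseteq W$ of dimension $j$ there is a residue map
$$\res_U:\St(W)\to\St(U)\otimes\St(W/U).$$
It sends $\langle v_1,\dots,v_n\rangle$ to $\langle v_1,\dots,v_j\rangle\otimes\langle\bar v_{j+1},\dots,\bar v_n\rangle$ if $v_1,\dots,v_j$ span $U$. It kills a symbol if no subset of its entries spans $U$. Let $F_{j,x}\subseteq\St(W)$ be the span of the symbols with at most $j$ bad entries.

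\begin{Lemma}\label{l:res}
The residue maps induce an isomorphism
$$F_{j,x}/F_{j-1,x}\cong\bigoplus_{U\subseteq\ker x,\ \dim U=j}\St(U)\otimes\St_x(W/U).$$
\end{Lemma}
\proof
Choose a complement to each $U$. Wedge product then gives a right inverse, and we must show that it is onto. Let $v_1,\dots,v_j$ span $U$, let $v_{j+1},\dots,v_n$ be good, and let $u\in U$. The relation attached to the $n+1$ vectors $v_1,\dots,v_n,v_n+u$ shows that replacing $v_n$ by $v_n+u$ changes $\langle v_1,\dots,v_n\rangle$ by an element of $F_{j-1,x}$. So every good entry can be moved into the complement.
\qed

\subsection{The modules $\cR^d(W)$}\label{ss:R}
Let $\cS(W)$ be the space of locally constant, compactly supported functions $W^\vee\to\QQ$. Put
$$\cR^0(W):=\{f\in\cS(W)\otimes\St(W)\mid f(x)\in\St_x(W)\text{ for all }x\},$$
$$\cR^d(W):=\cR^0(W)\otimes\Sym^dW.$$
Goodness is an open condition on $x$. So the spaces $\St_x(W)$, $B_s(W)_x$, $K(W)_x$ and $F_{j,x}$ are the stalks of sheaves on $W^\vee$. Since $W^\vee$ is locally compact and totally disconnected, taking compactly supported sections is exact.

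We prove the following in \S\ref{s:Van}.

\begin{Vanishing}
If $\dim W\geq2$ and $d\geq1$, then $H_*(\GL(W),\cR^d(W))=0$.
\end{Vanishing}

Let $B_\bullet(W)$ be the bar complex formed from the modules $\cR(W_i):=\bigoplus_d\cR^d(W_i)$. By Lemma~\ref{l:Koszul} its homology is a single module $\cK(W)\subseteq B_n(W)$ in the top degree. Write $B^0_\bullet(W)$ and $\cK^0(W)$ for the parts with $d=0$.

\subsection{Leading terms}\label{ss:lead}
For a line $L=\QQ v$ define $\ev:\cR(L)\to V$ by
$$\mathbf 1_{\{x(v)\in a+\hat\ZZ\}}\otimes\frac{v^{k-1}}{(k-1)!}\longmapsto[a]_k\qquad(0\neq a\in\QQ/\ZZ).$$
By (D1) this is well defined, independent of $v$, and $\GL(L)$-invariant. Taking tensor products gives a $\GL(W)$-invariant map $\ev:B_n(W)\to V^{\otimes n}$. Let $\cB$ and $\cB^0$ be the $\QQ_\ell$-spans in $T(V)$ of $1$ and the images of all the $\cK(W)$ and all the $\cK^0(W)$, respectively. Both are shuffle subalgebras, graded by length.

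We now compute the generators \eqref{e:gen}. Each derivation $D_y$ adds at least one letter to a word in the $X_a^{(j)}$. So the coefficient \eqref{e:gen} has length at most $m$. Call its component of length $m$ its \emph{leading term}. Let $\Psi$ be the generating series, in variables $t_1,\dots,t_m$, of the leading terms for all $j_1,\dots,j_m$. Put $P(a;t):=\sum_k[a]_kt^{k-1}$ and $a_{m+1}:=b$.

Up to longer words and words with a repeated index,
$$D_y\,X_c^{(j)}=\sum_{a,k}y([a-c]_k)\,\ad(X)^j\big[X_a^{(k-1)},X_c\big].$$
Thus the last derivation to act inserts some letter $a_i$ next to $a_{i+1}$ or next to $a_{i-1}$. This gives
$$\Psi=\sum_{i=1}^mP(a_i-a_{i+1};t_i)\,\Psi_i^+-\sum_{i=2}^mP(a_i-a_{i-1};t_i)\,\Psi_i^-.$$
Here $\Psi_i^\pm$ is the series obtained by deleting $a_i$ and replacing $t_{i\pm1}$ by $t_{i\pm1}+t_i$. (The series do not depend on a variable attached to $b$.) This is the recursion that defines $I(u)$. Hence, for a basis $u_1,\dots,u_m$ of $W$,
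\begin{equation}\label{e:lead}
\Psi=\ev\Big(\mathbf 1_{\{x(u_i)\in a_i-b+\hat\ZZ\ \text{for all }i\}}\,I(u)\otimes\exp(t_1u_1+\dots+t_mu_m)\Big).
\end{equation}

Suppose that $I(u)$ is good on a compact open subset of $W^\vee$. That subset is a finite disjoint union of boxes as in \eqref{e:lead}, taken for a basis $u/N$ with $N$ sufficiently divisible, and $I(u/N)=I(u)$. So by Lemma~\ref{l:Koszul}, \emph{the algebra $\cB$ is generated by the leading terms of the generators} \eqref{e:gen}, \emph{and $\cB^0$ is generated by those with all $j_i=0$.}

\subsection{Proof of the Extension Theorem}\label{ss:ProofExt}
\subsubsection{}
We first show that
\begin{equation}\label{e:B}
\cB=\cB^0+\cB^0V^+\cB^0+\cB^0V^+\cB^0V^+\cB^0+\cdots.
\end{equation}
Let $B'_\bullet\subseteq B_\bullet(W)$ be the span of the summands that contain a factor $\cR^{d_i}(W_i)$ with $d_i\geq1$ and $\dim W_i\geq2$. It is a subcomplex, and $B'_n=0$. By Shapiro's lemma, the K\"unneth formula and the Vanishing Theorem, its terms have no $\GL(W)$-homology.

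The quotient $B_\bullet(W)/B'_\bullet$ is the direct sum of the complexes
$$B^0_\bullet(W_0)\otimes\cR^{d_1}(L_1)\otimes B^0_\bullet(W_1)\otimes\dots\otimes\cR^{d_s}(L_s)\otimes B^0_\bullet(W_s).$$
Here $W=W_0\oplus L_1\oplus\dots\oplus L_s\oplus W_s$, the $L_i$ are lines, all $d_i\geq1$, and the $W_i$ may be zero. So the homology of the quotient is a single module $\cK'\subseteq B_n(W)$, obtained by replacing each $B^0_\bullet(W_i)$ by $\cK^0(W_i)$.

It follows that the inclusion $\cK(W)\subseteq\cK'$ is an isomorphism on $\GL(W)$-coinvariants. The two modules therefore have the same image under $\ev$. With (D3) this gives \eqref{e:B}.

\subsubsection{}
Project $T(V)$ onto $T(V_1)$ by killing $V^+$. A generator \eqref{e:gen} has weight $m+\sum j_i$ and length at most $m$. So it projects to zero unless all $j_i=0$, in which case it projects to its leading term. Hence $\cA$ projects into $\cB^0$.

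Now split the matrix $D$ in \eqref{e:C} as $D_1+D_+$, with entries in $V_1$ and $V^+$. Then
$$C=C_1+C_1D_+C_1+C_1D_+C_1D_+C_1+\cdots,\qquad C_1:=1+D_1+D_1D_1+\cdots.$$
For a circular representation the entries of $C_1$ lie in $\cB^0$. So \eqref{e:B} gives $\cA\subseteq\cB$. Conversely, by \S\ref{ss:lead}, every element of $\cB$ of length $m$ agrees with an element of $\cA$ up to terms of smaller length. By induction on length, $\cA=\cB$. In particular $\cA V^+\subseteq\cA$.

\subsubsection{}
A class in $H^1(G_{F,S},M)$ defines an extension of $\QQ_\ell$ by $M$, which is a Tate representation. By \eqref{e:C}, its new matrix coefficients lie in $\cA V^+$. So the extension is circular, and $G_\Omega$ acts on it trivially.
\qed

\section{Proof of the Vanishing Theorem}\label{s:Van}

Fix $W$ of dimension $n\geq2$, and fix $d\geq1$. Put $G:=\GL(W)$ and $E:=\Sym^dW$.

\subsection{The boundary map}
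Let $U\subset W$ be a hyperplane. Let $P$ be its stabilizer, $P^u$ the unipotent radical of $P$, and $P^r:=P/P^u$. Put $E_U:=\Sym^d(W/U)$.

Let $\cM$ be a smooth representation of $\GL(W\otimes\Af)$. The residue maps at all hyperplanes, Shapiro's lemma and the projection $E\to E_U$ give a map
$$\beta:H_*(G,\St(W)\otimes E\otimes\cM)\to H_*(P^r,\St(U)\otimes E_U\otimes\cM_{P^u}).$$
The functor $\cM\mapsto\cM_{P^u}$ is exact, because $P^u$ is dense in its adelic points and these form a union of compact groups. So $\beta$ comes from a natural map between chain complexes that are exact in $\cM$ and commute with filtered colimits. Let $h_*(\cM)$ be the homology of the mapping cone.

For $N\geq3$ let $\cL_N$ be the set of lattices $\Lambda\subset W$ equipped with a basis of $\Lambda/N\Lambda$. For a prime $p\nmid N$ define endomorphisms of $\QQ[\cL_N]$ by
$$T_p[\Lambda]:=\sum_{[\Lambda':\Lambda]=p}[\Lambda'],\qquad
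\varepsilon_p[\Lambda]:=T_p[\Lambda]-\frac{p^{n-1}-1}{p-1}[\Lambda]-p^{n-1}[p^{-1}\Lambda].$$
The level structures are carried along by the inclusions.

\begin{Proposition}\label{p:Hecke}
For fixed $N$ and all sufficiently large $p$, the operator $\varepsilon_p$ is bijective on $h_*(\QQ[\cL_N])$.
\end{Proposition}

\subsubsection{Differential forms}
Let $Y$ be the space of Euclidean norms on $W\otimes\mathbb R$ up to scaling, and let $\bar Y$ be its Borel--Serre bordification \cite{BS}. Each hyperplane $U$ gives an open face $e_U$ of $\bar Y$. Restriction of norms extends to a map $\pi_U$ from $Y\cup e_U$ to the analogous space $Y(U)$.

The homology of $(\bar Y,\partial\bar Y)$ is $\St(W)$ in degree $n-1$. That of $(\bar e_U,\partial\bar e_U)$ is $\St(U)$ in degree $n-2$. The boundary map between them is $\pm\res_U$. Put
$$Z:=G\backslash(\bar Y\times\cL_N),\quad Z':=P\backslash(\bar e_U\times\cL_N),\quad Z'':=P\backslash(\bar Y(U)\times\cL_N).$$
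These are compact orientable manifolds with corners. The space $Z'$ is a union of closed faces of $Z$, and it is a bundle of $(n-1)$-dimensional tori over $Z''$.

Let $\cE$ be the complex of smooth forms on $Z$ with values in the real dual $E^*$ that satisfy two conditions:
\begin{itemize}
\item They vanish near every boundary point that is not in an open face $e_U$.
\item Near each open face $e_U$ they are pulled back by $\pi_U$ from a form with values in the line $E_U^*\subseteq E^*$.
\end{itemize}
We view such a form as a $G$-equivariant family $(\omega_\Lambda)_{\Lambda\in\cL_N}$ of forms on $\bar Y$. Then $T_p$ and $\varepsilon_p$ act on $\cE$. There is an equivariant exact sequence
$$0\to\Omega_c^\bullet(Z,E^*)\to\cE\to\Omega_c^\bullet(Z'',E_U^*)\to0,$$
where the subscript means compact support in the interior. By the previous paragraph, its connecting map is the transpose of $\beta$, up to sign and a shift of degree. So it suffices to show that $\varepsilon_p$ is bijective on the finite-dimensional space $H^*(\cE)$.

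Since $p^{-1}\in G$, the operator $[\Lambda]\mapsto[p^{-1}\Lambda]$ acts on $H^*(\cE)$ as $p^d$ times an element of the finite group $(\ZZ/N\ZZ)^\times$. It therefore suffices to prove that
\begin{equation}\label{e:small}
T_p=o(p^{n-1+d})\quad\text{on }H^*(\cE).
\end{equation}

\subsubsection{Duality}
Let $\cE'$ be the kernel of the surjection
$$\Omega^\bullet(Z,E)\to\Omega^{\bullet-n+1}(Z'',E_U)$$
given by restricting to $Z'$, projecting to $E_U$, and integrating over the tori. By Stokes's theorem, Poincar\'e duality on $Z$ and $Z''$, and the five lemma, the pairing $\int_Z\omega\wedge\eta$ puts $H^*(\cE)$ and $H^*(\cE')$ in perfect duality.

For $\eta\in\cE'$, consider the $E_U$-valued form on $Z'$ that it defines. Its part of top degree along the tori has integral zero on each torus, so it is exact along the tori. Choose primitives smoothly, lift them to $E$, and extend them to a form $\alpha\in\cE'$. After replacing $\eta$ by $\eta-d\alpha$ we may assume:
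\begin{itemize}
\item[$(*)$] The part of top degree along the tori of the image of $\eta|_{Z'}$ in $E_U$ vanishes identically.
\end{itemize}
Fix closed forms $\omega\in\cE$ and $\eta\in\cE'$, with $\eta$ satisfying $(*)$. We estimate $\int_ZT_p\omega\wedge\eta$. Norms of forms refer to a $G$-invariant metric on $Y$, and implied constants do not depend on $p$.

\subsubsection{A bound for $\omega$}
Let $m_1\leq\dots\leq m_n$ be the successive minima of a lattice $\Lambda'\in\cL_N$ at a point $y\in Y$. We claim that $\omega_{\Lambda'}$ vanishes at $y$ unless $m_{n-1}\ll m_1$, and that
\begin{equation}\label{e:omega}
|\omega_{\Lambda'}(w_1\cdots w_d)|\ll|w_1|\cdots|w_d|/m_n^d\qquad(w_i\in W).
\end{equation}
By compactness of $Z$, it suffices to check this near each point of $\bar Y$. Only the points of the faces $e_U$ need comment. There $\pi_U$ is Lipschitz, and the primitive linear form on $\Lambda'$ with kernel $U$ has norm $\asymp1/m_n$. This proves the claim.

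\subsubsection{A bound for $\eta$}
The interior of $Z$ is covered by finitely many Siegel sets. Each is attached to some $\Lambda\in\cL_N$ and a basis $e_1,\dots,e_n$ of $\Lambda$. A point of it is given by a matrix $\mathrm{diag}(a_i)\cdot(u_{ij})$, with $(u_{ij})$ upper unitriangular, where the $u_{ij}$ and the ratios $\rho_i:=a_i/a_{i+1}$ are bounded.

The $\rho_i$ and $u_{ij}$ are smooth coordinates on the compact closure of the Siegel set in $\bar Y$. The face of $U=\QQ e_1+\dots+\QQ e_{n-1}$ is given by $\rho_{n-1}=0$, and the $u_{in}$ are coordinates along its tori. One has
$$|e_i|\asymp a_i,\quad|d\rho_i|\ll\rho_i,\quad|du_{ij}|\ll\frac{a_j}{a_i},\quad
d\mathrm{vol}\asymp\Big(\prod_{i<j}\frac{a_i}{a_j}\Big)d\mu,$$
where $d\mu:=\prod du_{ij}\prod d\rho_i/\rho_i$.

Write $\eta_\Lambda$ as a sum of terms $f\,\nu\otimes e_{i_1}\cdots e_{i_d}$, with $f$ smooth and $\nu$ a wedge product of coordinate differentials. We claim that every term satisfies
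\begin{equation}\label{e:eta}
|f|\,|\nu|\,|e_{i_1}|\cdots|e_{i_d}|\,d\mathrm{vol}\ll a_n^d\,\rho_{n-1}\,d\mu.
\end{equation}
Without the factor $\rho_{n-1}$ this is immediate. That factor is gained if some $i_k<n$, if $\nu$ omits some $du_{in}$, or if $\nu$ contains $d\rho_{n-1}$. In the remaining case $(*)$ says that $f$ vanishes when $\rho_{n-1}=0$, so $f\ll\rho_{n-1}$.

\subsubsection{Conclusion}
Let $\Lambda'\supset\Lambda$ have index $p$. Its successive minima satisfy $a_i/p\ll m_i\ll a_i$ and $\prod m_i\asymp p^{-1}\prod a_i$. Hence
$$m_n\gg a_n/p,\qquad m_n^2\geq m_nm_{n-1}\gg a_na_{n-1}/p.$$
By \eqref{e:omega} and \eqref{e:eta},
$$|\omega_{\Lambda'}\wedge\eta_\Lambda|\ll(a_n/m_n)^d\rho_{n-1}\,d\mu\ll p^{d-1/2}\rho_{n-1}^{1/2}\,d\mu.$$
On the support of $\omega_{\Lambda'}$ one has $m_{n-1}\ll m_1$, and so $\rho_i\gg1/p$ for $i\leq n-2$. There are fewer than $2p^{n-1}$ lattices $\Lambda'$. Therefore
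$$\int_ZT_p\omega\wedge\eta\ll p^{n-1+d-1/2}(\log p)^{n-2}.$$
This proves \eqref{e:small}, and with it Proposition~\ref{p:Hecke}.
\qed

\begin{Proposition}\label{p:beta}
The map $\beta$ is an isomorphism for $\cM=\cS(W)$.
\end{Proposition}
\proof
For a finite nonempty set $\Sigma$ of primes, let $\cS_\Sigma$ be the tensor product of the local factors of $\cS(W)$ at the primes in $\Sigma$. Let $\cM_\Sigma$ be the tensor product of $\cS_\Sigma$ with the vector space freely generated by the adelic lattices away from $\Sigma$.

For $p\notin\Sigma$ define $\cM_\Sigma\to\cM_{\Sigma\cup\{p\}}$ by sending a lattice $\Lambda_p$ to the characteristic function of $\Hom(\Lambda_p,\ZZ_p)$. Then $\cS(W)=\varinjlim\cM_\Sigma$. A nonzero vector of $\FF_p^n$ lies in $(p^{n-1}-1)/(p-1)$ hyperplanes, and the zero vector lies in $p^{n-1}$ more. So this map kills the image of $\varepsilon_p$.

Resolve $\cS_\Sigma$ by direct sums of permutation modules on the cosets of principal congruence subgroups of level at least $3$. This gives a resolution of $\cM_\Sigma$ by direct sums of modules $\QQ[\cL_N]$, compatible with $\varepsilon_p$ for $p\notin\Sigma$. Any class in $h_*(\cM_\Sigma)$ comes from a subcomplex with only finitely many summands. By Proposition~\ref{p:Hecke} and the five lemma, the class lies in the image of $\varepsilon_p$ for large $p$. It therefore dies in $h_*(\cM_{\Sigma\cup\{p\}})$. Hence $h_*(\cS(W))=0$.
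\qed

\subsection{End of the proof}
We use repeatedly the fact that a group has no homology with coefficients in a module on which $z-1$ is bijective for some central element $z$.

\subsubsection{}\label{sss:restrict}
The maps
$$\cS(W)_{P^u}\longrightarrow\cS(W/U)\longleftarrow\cR^0(W/U)$$
become isomorphisms after applying $H_*(P^r,\St(U)\otimes E_U\otimes-)$.

To see this, let $z_p\in P^r$ act as $1$ on $U$ and as $p$ on $W/U$. The second map is injective, and $z_2$ acts on its cokernel, tensored with $E_U$, as $2^d$.

The first map is onto. Its kernel is formed from the functions supported where $x|_U\neq0$. Filter it by the least prime $p$ such that $x_p|_U\neq0$. The $p$-th graded piece is the tensor product of a factor at $p$ and a smooth module away from $p$. The factor at $p$ is computed by integrating over the fibers of $x_p\mapsto x_p|_U$, so $z_p$ acts on it as $p$. On each vector of the other factor $z_p$ acts with finite order. After tensoring with $E_U$, the operator $z_p$ is thus locally finite, with eigenvalues of absolute value $p^{d+1}$. So the graded pieces have no homology.

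\subsubsection{}
We now argue by induction on $n$. Lemma~\ref{l:res} gives a filtration
$$\cR^0(W)=F_0\subseteq F_1\subseteq\dots\subseteq F_n=\St(W)\otimes\cS(W),$$
in which $F_j/F_{j-1}$ is induced from the module $\St(U')\otimes\cR^0(W/U')$ of the stabilizer of a $j$-dimensional subspace $U'$.

Let $j\geq1$, and let $z$ act as $2$ on $U'$ and as $1$ on $W/U'$. Filter $E$ by degree in $U'$. On the $i$-th homology of the unipotent radical with coefficients in $\Sym^aU'\otimes\Sym^{d-a}(W/U')$, the element $z$ acts as $2^{i+a}$. Only $i=a=0$ can contribute, and so
$$H_*(G,F_j/F_{j-1}\otimes E)=H_*(\GL(U'),\St(U'))\otimes H_*(\GL(W/U'),\cR^d(W/U')).$$
This vanishes for $j=n$ because $d\geq1$. It vanishes for $1\leq j\leq n-2$ by induction. The Vanishing Theorem is therefore equivalent to the bijectivity of
$$H_*(G,F_{n-1}\otimes E)\to H_*(G,F_{n-1}/F_{n-2}\otimes E).$$
The source equals $H_*(G,F_n\otimes E)$. By \S\ref{sss:restrict} the map is identified with $\beta$, which is bijective by Proposition~\ref{p:beta}.
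\qed

\section{Proof of the Main Theorem}\label{s:Main}

\subsection{Reductions}
\subsubsection{}
By \eqref{e:sandwich} it suffices to prove that $\Omega$ has no cyclic extension of degree $\ell$. The second assertion of the theorem then follows as well, since the kernel in question lies between $\Gal(\QQbar/\Qcirc)$ and $G_\Omega$.

\subsubsection{}\label{sss:facts}
Put $H^i(K,S):=H^i(G_{K,S},\FF_\ell)$ and $h^i(K,S):=\dim H^i(K,S)$. The set $S$ is always finite and contains the primes above $\ell$. We use the following standard facts \cite[Ch.~VIII]{NSW}, valid when $\ell$ is odd or $K$ is totally imaginary.
\begin{itemize}
\item $G_{K,S}$ has $\ell$-cohomological dimension at most $2$. In particular, corestriction is surjective on $H^2$.
\item $h^1(K,S)=1+r_2(K)+h^2(K,S)$.
\item If $\mu_\ell\subset K$, then $h^2(K,S)=\dim\Cl_S(K)/\ell+\#S-1$, where $\#S$ counts finite primes of $K$.
\end{itemize}

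\subsubsection{}\label{sss:adm}
Call a field \emph{admissible} if it has the form $L=F(T/\ell^m)$. Here $F=\QQ(\mu_N)$ with $4\ell\mid N$, and $T$ is a $G_\QQ$-stable lattice in a finite direct sum of representations $\mathbf A_{N',r}$ with $N'\mid N$. Then $L$ is Galois over $\QQ$, and $L/F$ is an $\ell$-extension. Every number field in $\Omega$ lies in an admissible field.

Put $L_j:=L(\mu_{\ell^j})$ for $j\leq\infty$, and similarly for other fields. Let $S$ be a finite set of rational primes containing those that divide $N$. By the Ferrero--Washington theorem \cite{FW}, the numbers $h^2(F_j,S)$ are bounded by a constant $c$. By Shapiro's lemma and d\'evissage, the numbers $h^2(L_j,S)$ are bounded too. They are nondecreasing in $j$, so they are eventually constant.

\begin{Lemma}\label{l:finite}
The image of $H^1(L_\infty,S)$ in $\Hom(G_\Omega,\FF_\ell)$ is finite.
\end{Lemma}
\proof
Let $T'$ be the lattice of polynomial functions $T^{\oplus\operatorname{rk}T}\to\ZZ_\ell$ of degree at most $e$, with coefficients in $\QQ_\ell$. The module $T'/\ell$ embeds in the locally constant $\FF_\ell$-valued functions on $T^{\oplus\operatorname{rk}T}$. By Mahler's theorem it exhausts them as $e\to\infty$. The group $\Gal(L/F)$ has a free orbit on $(T/\ell^m)^{\oplus\operatorname{rk}T}$. So for large $e$ the module $T'/\ell$ contains the regular representation of $\Gal(L_\infty/F_\infty)$. By Shapiro's lemma it suffices to show that $H^1(G_{F_\infty,S},T'/\ell)$ has finite image in $\Hom(G_\Omega,T'/\ell)$.

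The representation $T'\otimes\QQ_\ell$ is circular. Choose $k$ so that $T'(k)\otimes\QQ_\ell$ has all weights at least $2$. Note that $T'(k)/\ell\cong T'/\ell$. By the Extension Theorem, the image of
$$H^1(G_{F_j,S},T'(k))\to H^1(G_{F_j,S},T'/\ell)$$
dies on $G_\Omega$. The cokernel is $H^2(G_{F_j,S},T'(k))[\ell]$. Its dimension is at most
$$\dim H^2(G_{F_j,S},T'/\ell)\leq c\operatorname{rk}T',$$
because $T'/\ell$ is unipotent. This bound is independent of $j$.
\qed

\subsection{Choice of a field}\label{ss:K}
\subsubsection{}
Fix an identification of $\mu_\ell$ with $\FF_\ell$. Let $\theta\in\Omega^\times$, and let $b_0$ be its Kummer character of order dividing $\ell$. We must show that $b_0$ vanishes on $G_\Omega$.

Choose an admissible field $L'$ containing $\theta$. Let $S'$ consist of $\ell$ and the rational primes above which $\theta$ is not a unit. Choose an admissible field $L\supseteq L'$ such that all local degrees of $L_\infty/L'_\infty$ above $S'$ are divisible by $\ell$. This is possible. For $q\neq\ell$, the field $L'_\infty$ is finitely ramified at $q$, and $\Omega$ contains the $\ell$-power roots of $q$. At $\ell$, the field $L'_\infty$ has finite residue fields, and $\Omega$ contains all roots of unity. Take $S\supseteq S'$ as in \S\ref{sss:adm}.

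\subsubsection{}
Put $K:=L_j$, where $j$ is so large that no prime of $K$ above $S$ splits in $K_\infty$ and $h:=h^2(L_j,S)$ has reached its final value. Put $r:=[K:\QQ]/2$. We may take $r$ as large as we like while $h$ stays fixed.

Put $H:=H^1(K,S)$. Let $\zeta\in H$ be a character that cuts out the first layer of the $\ZZ_\ell$-extension $K_\infty/K$. Let $\mathcal Y\subseteq H$ and $\mathcal Y'\subseteq H^2(K,S)$ be the subgroups of classes that are locally trivial at all primes above $S$. Then $\mathcal Y$ is dual to $\Cl_S(K)/\ell$, so $\dim\mathcal Y\leq h$. Also $\zeta\notin\mathcal Y$.

\subsubsection{}
We claim that
\begin{equation}\label{e:b0}
b_0\smile\zeta\in\mathcal Y'.
\end{equation}
At primes not above $S'$ both characters are unramified. At a prime $v$ above $S'$, the local invariant is $\pm\zeta(\mathrm{rec}_{K_v}\theta)$. On the $\ell$-power roots of unity, $\mathrm{rec}_{K_v}\theta$ acts as $(\mathrm{rec}_{L'_v}\theta)^{[K_v:L'_v]}$. The exponent is the index of $\Gal(K_{v,\infty}/K_v)$ in $\Gal(L'_{v,\infty}/L'_v)$, multiplied by $[K_{v,\infty}:L'_{v,\infty}]$. So this element is an $\ell$-th power in $\Gal(K_{v,\infty}/K_v)$, and the invariant is zero.

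\subsubsection{}\label{sss:Q}
Let $Q$ be a finite, possibly empty, set of primes of $K$ not above $S$, whose Frobenius elements are killed by $\mathcal Y$ but not by $\zeta$. Let $\Sigma$ consist of $Q$ and the primes above $S$. Put
$$A_\Sigma:=\{a\in H^1(K,\Sigma)\mid a\text{ vanishes on }G_\Omega\},\qquad
\mathcal N:=\{z\in H\mid z\smile\zeta=0\}.$$

\begin{Lemma}\label{l:mult}
Cup product with $\zeta$ maps $H^1(K,\Sigma)$ onto $H^2(K,\Sigma)$. If $a\in A_\Sigma$, $z\in\mathcal N$ and $b\in H^1(K,\Sigma)$ satisfy $b\smile\zeta=a\smile z$, then $b\in A_\Sigma$.
\end{Lemma}
\proof
The primes of $Q$ are trivial in $\Cl_S(K)/\ell$ and inert in $K_\infty$. So by \S\ref{sss:facts}, for all $i$,
$$h^2(K_i,\Sigma)\leq h+\#Q=h^2(K,\Sigma).$$
Hence all the corestriction maps on $H^2$ in the tower are bijective.

Let $R:=\FF_\ell[[\Gal(K_\infty/K)]]\cong\FF_\ell[[t]]$, with its tautological Galois action. By Shapiro's lemma, reduction modulo $t$ gives $H^2(G_{K,\Sigma},R)\cong H^2(K,\Sigma)$. The sequence $0\to R\xrightarrow{t}R\to\FF_\ell\to0$ therefore gives an exact sequence
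$$H^1(G_{K,\Sigma},R)\to H^1(K,\Sigma)\xrightarrow{\ \partial\ }H^2(G_{K,\Sigma},R)\to0.$$
The map $\partial$ is identified with a nonzero multiple of cup product with $\zeta$. This proves the first assertion.

It also shows that $z$ lifts to a class $\tilde z\in H^1(G_{K,\Sigma},R)$, and that $\partial b$ is a multiple of $a\smile\tilde z$. Let $K'\subset\Omega$ be the field cut out by $a$. Over $K'$ the class $\partial b$ vanishes, so $b$ lifts to a cocycle $\tilde b:G_{K',\Sigma}\to R$.

The restriction of $\tilde b$ to $G_{K'_\infty}$ is a homomorphism. Apply Lemma~\ref{l:finite} to an admissible field containing $K'$. It shows that $\tilde b(G_\Omega)$ is finite. This finite group is stable under multiplication by an open subgroup of $\Gal(K_\infty/K)\subset R^\times$, and $R$ is a domain. So $\tilde b(G_\Omega)=0$, and hence $b\in A_\Sigma$.
\qed

\medskip
Taking $Q$ empty, we get
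\begin{equation}\label{e:N}
\dim\mathcal N=r+1,\qquad\mathcal N\subseteq A_S,\qquad A_S\smile\mathcal N\subseteq A_S\smile\zeta.
\end{equation}
By \eqref{e:b0}, the following proposition shows that $b_0\in A_S+\mathcal N=A_S$. It therefore completes the proof of the Main Theorem.

\begin{Proposition}\label{p:last}
If $r$ is large enough, then $\mathcal Y'\subseteq A_S\smile\zeta$.
\end{Proposition}

\subsubsection{The base field}
Put $k:=\QQ$ if $\ell$ is odd, and $k:=\QQ(i)$ if $\ell=2$. Every element of $k$ has an $\ell$-th root in $\Omega$. For odd $\ell$ this was noted in \S\ref{ss:Omega}.

For $\ell=2$, the Galois closure over $\QQ$ of a quadratic extension of $k$ has a group that embeds in the dihedral group of order $8$. It therefore lies in $\QQ^{{\rm ab}+\epsilon}$. By Anderson's theorem \cite{Anderson}, that field is generated over $\Qab$ by fourth roots of primes and square roots of monomials in the numbers $2\sin\pi a$. All of these lie in $\Omega$.

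\subsubsection{A generic element}\label{sss:g}
The group $\Delta:=\Gal(K/k)$ acts on $H$. It fixes $\zeta$ and preserves $\mathcal N$ and $\mathcal Y$. Let $1\neq\tau\in\Delta$, with fixed field $K^\tau$. The Hochschild--Serre sequence and \S\ref{sss:facts} give
$$\dim H^\tau\leq h^1(K^\tau,S)+1\leq r/2+h+2.$$
Hence $\dim(\tau-1)\mathcal N\geq r/2-h-1$.

So the linear forms on $H$ that vanish on $(\tau-1)\mathcal N$ for some $\tau\neq1$ make up a proportion at most $2r\ell^{h+1-r/2}$ of all linear forms. Those that vanish on $\mathcal Y$ and send $\zeta$ to $1$ make up a proportion at least $\ell^{-h-1}$. For large $r$ we can therefore choose $g\in G_{K,S}$ such that:
\begin{itemize}
\item $\zeta(g)=1$, and $y(g)=0$ for all $y\in\mathcal Y$.
\item For every $\tau\neq1$ in $\Delta$ there is a $z\in\mathcal N$ with $(\tau z)(g)\neq z(g)$.
\end{itemize}
These conditions depend only on the image of $g$ in the abelianization.

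\subsubsection{The duality pairing}
Fix a decomposition group $G_u$ at each prime $u$ of $K$. Let $\Sigma$ be as in \S\ref{sss:Q}, and let $y\in\mathcal Y$. Then $y$ vanishes on $G_u$ for every $u\in\Sigma$. Given a $2$-cocycle $\xi$ on $G_{K,\Sigma}$, choose a $2$-cochain $\kappa$ with $\delta\kappa=\xi\smile y$, and put
$$\langle\xi,y\rangle:=\sum_{u\in\Sigma}\inv_u(\kappa|_{G_u}).$$
By the reciprocity law this depends only on the class of $\xi$. It is compatible with inflation from $S$ to $\Sigma$, since unramified $2$-cocycles are locally trivial. On $\mathcal Y'\times\mathcal Y$ it is, up to sign, the perfect pairing of Poitou and Tate \cite[I, \S4]{Milne}.

Suppose that the proposition is false. Then there is a linear form $\lambda$ on $H^2(K,S)$ that kills $A_S\smile\zeta$ but not $\mathcal Y'$. By duality,
$$\lambda(\xi)=\langle\xi,y\rangle+\sum_{u\mid S}c_u\inv_u\xi$$
for some nonzero $y\in\mathcal Y$ and some $c_u\in\FF_\ell$. The same formula extends $\lambda$ to $H^2(K,\Sigma)$.

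\subsubsection{A Heisenberg extension}
Choose $z\in\mathcal N$, not a multiple of $y$, such that
$$z(g)=0,\qquad z\smile y=0,\qquad\lambda(a\smile z)=0\quad\text{for all }a\in H.$$
By \eqref{e:N}, the last condition holds automatically for $a\in A_S$, and $A_S$ has codimension at most $h$ in $H$. So we are imposing at most $2h+1$ linear conditions on a space of dimension $r+1$, and $z$ exists for large $r$.

Choose a $1$-cochain $w$ on $G_{K,S}$ with $\delta w=-z\smile y$. Its restriction to $G_u$ is a character for each $u\in\Sigma$. For $a\in H^1(K,\Sigma)$ and $\xi=a\smile z$ we may take $\kappa=a\smile w$. This gives
$$\lambda(a\smile z)=\sum_{u\mid S}\inv_u\big(a\smile(w+c_uz)\big)+\sum_{u\in Q}\inv_u(a\smile w).$$
For $Q$ empty this expression vanishes for all $a\in H$. By Poitou--Tate duality, the image of $H$ in the sum of the local groups $H^1(G_u,\FF_\ell)$ $(u\mid S)$ is its own annihilator. So the family $(w+c_uz)_{u\mid S}$ comes from an element of $H$. Subtract that element from $w$. Then for every $Q$,
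\begin{equation}\label{e:lambda}
\lambda(a\smile z)=\sum_{u\in Q}\inv_u(a\smile w)\qquad(a\in H^1(K,\Sigma)).
\end{equation}

The triple $(z,y,w)$ is a homomorphism from $G_{K,S}$ to the Heisenberg group of order $\ell^3$. It is surjective, because $z$ and $y$ are independent. After multiplying $g$ by a commutator we may therefore assume that $w(g)\neq0$.

\subsubsection{The auxiliary prime}
By Chebotarev's theorem there is a prime $(\pi)$ of $k$, not above $S$ and split completely in $K$, with a prime $v$ of $K$ above it whose Frobenius element agrees with $g$ on $H$ and in the Heisenberg quotient. Let $Q$ be the set of primes of $K$ above $\pi$. Since $\Delta$ preserves $\mathcal Y$ and fixes $\zeta$, this set is as in \S\ref{sss:Q}.

For $a\in H^1(K,\Sigma)$ define a function on $Q$ by
$$\nu_a(u):=\inv_u(a\smile\zeta).$$
It vanishes at $u$ if and only if $a$ is unramified at $u$. For $z'\in\mathcal N$ define $f_{z'}:Q\to\FF_\ell$ by $z'|_{G_u}=f_{z'}(u)\,\zeta|_{G_u}$.

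If $b\smile\zeta=a\smile z'$, then $\nu_b=f_{z'}\nu_a$. By Lemma~\ref{l:mult}, the space $\{\nu_a\mid a\in A_\Sigma\}$ is therefore stable under multiplication by every $f_{z'}$. It contains a nowhere vanishing function, which comes from the Kummer character of $\pi$. By \S\ref{sss:g}, the functions $f_{z'}$ separate $v$ from every other element of $Q$. Hence some $a\in A_\Sigma$ is ramified at $v$ and at no other prime of $Q$.

For this $a$, formula \eqref{e:lambda} gives
$$\lambda(a\smile z)=\inv_v(a\smile w)\neq0,$$
because $w|_{G_v}$ is unramified and nonzero.

On the other hand, Lemma~\ref{l:mult} gives $b\in A_\Sigma$ with $b\smile\zeta=a\smile z$. Since $f_z(v)=z(g)=0$, we have $\nu_b=f_z\nu_a=0$. So $b$ is unramified at $Q$, and $b\in A_S$. Hence
$$\lambda(a\smile z)=\lambda(b\smile\zeta)=0.$$
This contradiction proves Proposition~\ref{p:last}, and with it the Main Theorem.
\qed

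\end{document}
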